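\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\af}{\mathfrak a}
\newcommand{\cf}{\mathfrak c}
\newcommand{\g}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\lf}{\mathfrak l}
\newcommand{\mf}{\mathfrak m}
\newcommand{\tf}{\mathfrak t}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbf G}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Uc}{\mathcal U}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\renewcommand{\Re}{\operatorname{Re}}

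\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{The trace formula and multiplicities of non-tempered representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Sarnak's density hypothesis in the archimedean spectral aspect for all irreducible cocompact arithmetic lattices. The multiplicity of an irreducible unitary representation in $L^2(\Gamma\bs G)$ is $O(\beta^{2/p+\eps})$, where $\beta$ is the standard majorant of the Plancherel density at its infinitesimal character and $p$ is the integrability exponent of its matrix coefficients. There is no restriction on the type or rank of the group, on the $K$-types or on the distance from the walls. The proof combines a sharp bound for the coefficient of a geometric conjugacy class in the trace formula, a count of singular classes, and test functions taken from the orbit method. As an application, we bound the cohomology of $\Gamma$ with large coefficients.
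\medskip

\noindent MSC-class: 11F72 (Primary) 22E40, 22E46, 11F75 (Secondary)
\end{abstract}

\section*{Introduction}

One studies the geometric side of the trace formula for what it reveals about the automorphic spectrum. Hoffmann~\cite{Ho} proposed to arrange it by geometric conjugacy classes and to make the global coefficient of each class explicit. The convergence of that expansion was proved by Chaudouard~\cite{Ch} for Lie algebras and by Finis and Lapid~\cite{FL} for groups. The coefficient of a semisimple class is a sum of volumes, and in this sense it is known. Spectral applications, however, require its true size, uniformly in the class, and also the number of classes with a given type of centraliser. The general estimates of \cite{ST} and~\cite{FM} lose a power at this point. We show that for anisotropic groups the loss can be avoided, and that the geometric side then yields the density hypothesis in the archimedean aspect.

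For an irreducible unitary representation $\pi$ of a semisimple Lie group~$G$, let $p(\pi)\in[2,\infty]$ be the infimum of the $p\ge2$ for which its $K$-finite matrix coefficients lie in~$L^p(G)$. The hypothesis, which goes back to Sarnak~\cite{Sa} and to Sarnak and Xue~\cite{SX}, is a substitute for the Ramanujan conjecture. It predicts that a natural family of size $V$ has $O(V^{2/p+\eps})$ members with $p(\pi)\ge p$. It was first stated for growing level; see \cite{Bl2}, \cite{GK} and~\cite{Lu} for that aspect.

For a fixed lattice and growing~$\pi$, Duistermaat, Kolk and Varadarajan~\cite{DKV} bounded the spherical spectrum in unit balls and showed that its non-tempered part is of lower order. Blomer~\cite{Bl1} used the Kuznetsov formula to obtain a density theorem in unit balls, with a better exponent than the predicted one, for Maass forms on $\SL_3(\mathbb Z)$. Fr\c{a}czyk, Harcos, Maga and Mili\'cevi\'c~\cite{FHMM} obtained power savings in both aspects for lattices coming from quaternion algebras. Assing and Jana~\cite{AJ} proved the spectral aspect for $\operatorname{GL}_n(\mathbb Z)$ when non-temperedness is measured at a finite place. We know of no published result with the predicted exponent for general groups.

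Here is our setting. Let $\G$ be a simply connected, absolutely almost simple, anisotropic group over a number field~$F$. We assume that $G=\G(F\otimes_\Q\R)$ is non-compact, although it may have compact factors. Let $\Gamma\subset\G(F)$ be an arithmetic subgroup, congruence or not, and let $m(\pi)$ be the multiplicity of $\pi$ in $L^2(\Gamma\bs G)$. Let $\hf$ be a Cartan subalgebra of the complexified Lie algebra of~$G$, with Weyl group~$W$. The infinitesimal character $\chi_\pi$ is a point of $\hf/W$, on which an invariant norm defines a distance. We set
\[
\beta(\mu)=\prod_{\alpha>0}\bigl(1+|\alpha(\mu)|\bigr),\qquad
\Pi(\mu)=\{\pi\text{ irreducible unitary}\mid\dist(\chi_\pi,\mu)\le1\}.
\]
The function $\beta$ majorises the Plancherel density. On the discrete series it is comparable to the formal degree.

\begin{theorem}\label{main}
For every $\eps>0$ and all $\mu\in\hf$, we have
\[
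\sum_{\pi\in\Pi(\mu)}m(\pi)\,\beta(\mu)^{1-2/p(\pi)}\ll_{\Gamma,\eps}\beta(\mu)^{1+\eps}.
\]
In particular, $m(\pi)\ll_{\Gamma,\eps}\beta(\chi_\pi)^{2/p(\pi)+\eps}$ for every irreducible unitary~$\pi$.
\end{theorem}

Multiplicities do not decrease when we pass to a subgroup of finite index or pull back along a surjection with compact kernel. The theorem therefore holds for every irreducible cocompact arithmetic lattice in a connected linear semisimple group without compact factors. In real rank at least two, arithmeticity is automatic by Margulis' theorem. A typical consequence is the bound
\[
\dim H^i(\Gamma,V)\ll(\dim V)^{i/n+\eps}\qquad(i\le n)
\]
for a cocompact arithmetic lattice in $\SU(n,1)$ and all irreducible finite-dimensional representations $V$ of that group.

We apply the trace formula to a function supported on the conjugacy classes near one large hyperbolic element $\exp\lambda$ and oscillating with frequency~$\mu$. In section~\ref{geom} we show that the normalised coefficient of each geometric class is $O(e^{\eps|\lambda|})$. A singular class has an orbital integral of size up to $\beta(\mu)^\theta$, where $\theta\le1$ depends on its centraliser. In section~\ref{sing} we show that there are only $O(e^{(1-\theta)\la\rho,\lambda\ra})$ such classes. The test function, which is constructed in section~\ref{test}, is not of positive type. In section~\ref{proof} we choose $\lambda$ and $\mu$ by an extremal argument in such a way that the dominant spectral terms are nevertheless positive.

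Several ingredients have precedents. Sarnak and Xue counted traces for~$\SL_2$. The factorisation of a regular elliptic term into an $L$-value and local densities appears in~\cite{FLN}. Test functions supported deep in a Weyl chamber occur in Deitmar's Lefschetz formula~\cite{De}, and localisation on coadjoint orbits is the method of Nelson and Venkatesh~\cite{NV}.

We do not study the dependence on~$\Gamma$, and our constants are ineffective because we use the Brauer--Siegel theorem. Nor do we treat isotropic groups. They would require estimates of the same quality for the weighted and non-semisimple terms considered in~\cite{Ho}.

\section{Prerequisites}

\subsection{Notation}

We identify the Lie algebra $\g$ of $G$ with its dual by the Killing form $\la\,,\ra$. A Cartan involution provides a maximal compact subgroup $K$, a Euclidean norm on $\g$ and a Cartan subspace~$\af$. We denote by $\af^+$ a closed Weyl chamber, by $W_0$ the Weyl group of~$\af$, by $w_0$ its longest element and by $\rho\in\af^+$ the half-sum of the positive roots with multiplicities. For $\nu\in\af^+$, put
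\[
s(\nu)=\max\{\la\nu,H\ra\mid H\in\af^+,\ \la\rho,H\ra\le1\}.
\]
The functions $\beta$ and $\dist$ extend by conjugation to all semisimple elements of~$\g_\C$, and
\begin{equation}\label{temperate}
1+|\mu|\ll\beta(\mu),\qquad
\beta(\mu')\ll\beta(\mu)\bigl(1+\dist(\mu,\mu')\bigr)^{\dim G}.
\end{equation}

Let $\gamma\in G$ be semisimple, with centraliser~$G_\gamma$. Its hyperbolic part is conjugate to $\exp H(\gamma)$ for a unique $H(\gamma)\in\af^+$. We write $D(\gamma)$ for the determinant of $1-\Ad\gamma$ on $\g/\g_\gamma$ and, for semisimple $X\in\g$, we write $D(X)$ for the determinant of $\ad X$ on $\g/\g_X$. The analogues for a reductive subgroup $L$ are $D^L$ and~$\beta^L$, and $D^{G/L}$ is the determinant on~$\g/\lf$. Over every local field, the Haar measures on reductive subgroups of maximal rank are those defined by the Killing form of the ambient group.

\subsection{Characters}

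An irreducible admissible representation $\pi$ is the Langlands quotient of a standard module
\[
S_\pi=\Ind_{P_\pi}^G(\tau_\pi\otimes e^{\nu_\pi}).
\]
Here $\nu_\pi\in\af^+$, the Levi component $L_\pi$ of the standard parabolic $P_\pi$ is the centraliser of~$\nu_\pi$, and $\tau_\pi$ is an irreducible tempered representation of~$L_\pi$. If $\sigma$ is a representation of finite length of a Levi subgroup~$L$, we denote by $\Phi_\sigma$ its character multiplied by~$|D^L|^{1/2}$. At regular elements we have
\begin{equation}\label{ind}
\Phi_{\Ind\sigma}(\gamma)=\sum_{\gamma'}\Phi_\sigma(\gamma'),
\end{equation}
where $\gamma'$ runs over the boundedly many $L$-conjugacy classes in $L$ that are $G$-conjugate to~$\gamma$.

\begin{theorem}\label{char}
\begin{enumerate}
\item[(i)] We have $\Phi_\pi=\Phi_{S_\pi}+\sum_{\pi'}n_{\pi'}\Phi_{S_{\pi'}}$, where $\chi_{\pi'}=\chi_\pi$ and $\nu_\pi-\nu_{\pi'}$ is a non-zero combination of positive roots with non-negative coefficients. The sum $\sum|n_{\pi'}|$ is bounded in terms of~$G$.
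\item[(ii)] The functions $\Phi_\tau$ for irreducible tempered representations $\tau$ of Levi subgroups are uniformly bounded.
\item[(iii)] If $\pi$ is unitary, then $1-2/p(\pi)\le s(\nu_\pi)\le1$, and there is $w\in W_0$ with $w\nu_\pi=-\nu_\pi$ and $w\tau_\pi\cong\tau_\pi$.
\end{enumerate}
\end{theorem}

The triangularity in (i) is IV.4.13 of~\cite{BW}. The coefficients are bounded because they are obtained, by translation to the walls, from finitely many Kazhdan--Lusztig--Vogan polynomials~\cite{Vo}. Harish-Chandra's formula expresses $\Phi_\tau$ for discrete series and their limits by exponentials of modulus at most one, with coefficients depending only on chambers. Assertion~(ii) then follows from \eqref{ind} and~\cite{KZ}. For~(iii), see chapters VII, VIII and Theorem~16.6 of~\cite{Kn}.

\begin{lemma}\label{exponents}
Let $\pi$ be unitary, and let $\pi'$ occur in Theorem~\ref{char}(i). There are constants $c_0>0$ and $A\ge1$, depending only on~$G$, such that the following hold.
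\begin{enumerate}
\item[(i)] $\Phi_{S_{\pi'}}(\gamma)\ll e^{\la\nu_{\pi'},H(\gamma)\ra}$ and $\Phi_\pi(\gamma)\ll e^{\la\nu_\pi,H(\gamma)\ra}$.
\item[(ii)] $|\nu_{\pi'}|\le|\nu_\pi|-c_0$.
\item[(iii)] $w_0\nu_\pi=-\nu_\pi$. If $\lambda\in\af$ is centralised by $L_\pi$ and $w_0\lambda=-\lambda$, then $\tau_\pi(\exp\lambda)=1$.
\item[(iv)] $\sum_{\pi\in\Pi(\mu)}m(\pi)\ll\beta(\mu)^A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) follows from \eqref{ind} and Theorem~\ref{char}(i),~(ii).

For (ii), note first that
\[
|\nu_\pi|^2-|\nu_{\pi'}|^2=|\nu_\pi-\nu_{\pi'}|^2+2\la\nu_\pi-\nu_{\pi'},\nu_{\pi'}\ra>0.
\]
The real part of $\chi_\pi$, taken with respect to the real span of the roots, has squared length $|\Lambda|^2+|\nu_\pi|^2$. Here $\Lambda$ is the Harish-Chandra parameter of a discrete series of a Levi subgroup. The numbers $|\Lambda|^2$ are rational with bounded denominator, hence so is the difference above. Since $\nu_\pi$ is bounded, (ii) follows.

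With $w$ as in Theorem~\ref{char}(iii), both $w\nu_\pi$ and $w_0\nu_\pi$ are antidominant, so they coincide. Thus $w_0^{-1}w$ lies in the Weyl group of~$L_\pi$, and $w\lambda=-\lambda$. On $\exp\R\lambda$, the central character of $\tau_\pi$ equals its own inverse and is therefore trivial.

A lowest $K$-type of $\pi$ has highest weight $O(1+|\chi_\pi|)$. Each copy of $\pi$ thus provides an eigenfunction of the Laplacian of the compact manifold $\Gamma\bs G$ with eigenvalue $O(1+|\chi_\pi|^2)$. Now (iv) follows from Weyl's law and~\eqref{temperate}.
\end{proof}

\subsection{Orbital measures on real Lie algebras}

Cartan subalgebras denoted by $\tf$ will be taken from a finite set of representatives that are stable under the Cartan involution. Let $L$ be the centraliser in $G$ of a subset of such a subalgebra. For semisimple $X\in\lf$ and a Schwartz function $\psi$ on~$\lf$, put
\begin{align*}
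\omega_X(\psi)&=\omega^L_X(\psi)=|D^L(X)|^{1/2}\int_{L/L_X}\psi(\Ad(l)X)\,dl,\\
\hat\psi(X)&=\int_\lf\psi(Y)e^{-i\la X,Y\ra}\,dY.
\end{align*}
Let $\Uc$ be the set of those $X\in\lf$ whose eigenvalues on $\g$ have modulus less than~$1$, and let $j$ be the Jacobian of the exponential map of~$L$. If $\hat\psi\in C_c^\infty(\Uc)$, we define $\psi_L\in C_c^\infty(\exp\Uc)$ by $\psi_L(\exp X)=j(X)^{-1/2}\hat\psi(X)$.

For regular $Y\in\lf$, let $\beta_X(Y)$ be the maximum of $\beta^{L_X}(Y')$ over the $L_\C$-conjugates $Y'$ of $Y$ in a Cartan subalgebra of~$\lf_{X,\C}$. It equals $1$ if $X$ is regular.

\begin{theorem}\label{orb}
\begin{enumerate}
\item[(i)] For regular $X$ and $R\ge1$, the measure $\omega_X$ gives mass $O(R^{\dim L})$ to the ball of radius $R$ about zero.
\item[(ii)] Let $\cf\subset\tf$ be a closed chamber for the imaginary roots. The measures $\omega_X$ for regular $X\in\cf$ extend to a weakly continuous family of measures $\omega_{X,\cf}$, $X\in\cf$. If $\omega_{X,\cf}\ne0$, its support contains~$X$. It is non-zero if and only if $\omega^{M_0}_{0,\cf}\ne0$, where $M_0$ is the subgroup with Cartan subalgebra $\tf$ whose roots are the imaginary roots vanishing on~$X$.
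\item[(iii)] Uniformly for semisimple $X$,
\[
\omega_X(\hat\psi)\ll\int_\lf|\psi(Y)|\,\beta_X(Y)\,|D^L(Y)|^{-1/2}\,dY.
\]
\item[(iv)] Every irreducible tempered representation $\tau$ of $L$ has a parameter $(\tf,\cf,\eta)$, with $\eta\in\cf$, such that
\[
\tr\tau(\psi_L)=c_\tau\,\omega_{\eta,\cf}(\psi),\qquad c_\tau\asymp1,\quad c_\tau>0.
\]
The measure $\omega_{\eta,\cf}$ is non-zero. The element $i\eta$ represents $\chi_\tau$ and is integral on imaginary coroots.
\end{enumerate}
\end{theorem}

Assertions (i)--(iii) belong to Harish-Chandra's theory of the invariant integral, for which we refer to Part~I of~\cite{Va}. The first follows from its boundedness by homogeneity. The last statement in (ii) follows by parabolic descent to the centraliser of the split part of~$\tf$ and semisimple descent at~$X$. Assertion~(iv) is Rossmann's character formula \cite{Ro1},~\cite{Ro2}.

We indicate why (iii) is uniform. Let $X$ and $Y$ range over connected components of the regular sets of two Cartan subalgebras. The function $|D^L(Y)|^{1/2}\hat\omega_X(Y)$ satisfies Harish-Chandra's differential equations in both variables. It therefore equals $\sum_wc_we^{-i\la X,wY\ra}$ with constant~$c_w$. It is bounded in $Y$ on a cone, so all the exponentials that occur have modulus at most one. This settles the regular case. For singular~$X$, the limit formula expresses $\omega_X$, up to one of finitely many constants, as the limit of $\prod_\alpha\partial_\alpha\,\omega_{X'}$ for $X'\to X$ in a fundamental Cartan subalgebra of~$\lf_X$. The product runs over the positive roots of~$\lf_X$, and it contributes the factor~$\beta_X(Y)$.

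\section{The coefficients on the geometric side}\label{geom}

\subsection{Grouping by geometric classes}

All elements of $\Gamma$ are semisimple, and their centralisers in $\G$ are connected and anisotropic. For $f\in C_c^\infty(G)$, the trace formula reads
\[
J(f):=\sum_\pi m(\pi)\tr\pi(f)=\sum_{[\gamma]}\frac{\vol(\Gamma_\gamma\bs G_\gamma)}{|D(\gamma)|^{1/2}}\,J(\gamma,f),
\]
where $[\gamma]$ runs over the conjugacy classes of $\Gamma$ and
\[
J(\gamma,f)=|D(\gamma)|^{1/2}\int_{G_\gamma\bs G}f(x^{-1}\gamma x)\,dx.
\]
As in~\cite{Ho}, we collect the terms belonging to one geometric conjugacy class $C$ of~$\G$. Their total coefficient is
\[
a(C)=\sum_{[\gamma]\subset C}\vol(\Gamma_\gamma\bs G_\gamma)\,|D(\gamma)|^{-1/2}.
\]

\begin{theorem}\label{coeff}
For every $\eps>0$ and every geometric class $C$, regular or not, that contains an element $\gamma\in\Gamma$, we have $a(C)\ll_\eps e^{\eps|H(\gamma)|}$.
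\end{theorem}

We embed $\G$ in some $\SL_m$ by a representation containing the adjoint one. Let $\Delta\in\Oc_F$ be the discriminant of the minimal polynomial of~$\gamma$. It is non-zero, and its absolute norm $N\Delta$ is at most $e^{O(1+|H(\gamma)|)}$.

\subsection{Local densities}

Choose an open compact subgroup $K_{\rm f}=\prod_{v<\infty}K_v$ of the finite adelic group that contains~$\Gamma$. Outside a finite set $S$ of places, $\G$ is a reductive closed subgroup scheme of~$\SL_m$, the Killing form is unimodular, and $K_v=\G(\Oc_v)$.

The discriminant of the Killing form on $\operatorname{Lie}\G/\operatorname{Lie}\G_\gamma$, multiplied by the determinant of $1-\Ad\gamma$ on that space, defines an invariant, nowhere vanishing section $\Omega$ of the square of the canonical bundle of~$C$. Over a local field, integration against $|\Omega|^{1/2}$ is the sum of the normalised orbital integrals over the rational orbits in~$C$. Let $d_v(C)$ be the measure of $C(F_v)\cap K_v$. For $v\notin S$ and a finite extension $E$ of~$F_v$, let $d_E(C)$ be the measure of $C(E)\cap\G(\Oc_E)$, and let $q_E$ be the order of the residue field.

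\begin{theorem}\label{crude}
\begin{enumerate}
\item[(i)] For each finite place $v$, the density $d_v(C)$ is bounded independently of~$C$.
\item[(ii)] If $S$ is large enough, there is a constant $b$ such that $d_E(C)\le q_E^{\,b}$ for all~$C$, all $v\notin S$ and all finite extensions $E$ of~$F_v$.
\end{enumerate}
\end{theorem}

Assertion (i) is due to Kottwitz and (ii) to Cluckers, Gordon and Halupczok; see Appendices A and B of~\cite{ST}. They are stated there for single semisimple orbits and for Gross's measure on the centraliser. Neither difference matters. The number of rational orbits in $C$ is bounded, and for fixed $v$ there are finitely many conjugacy classes of centralisers. In large residual characteristic, the quasi-split form of the centraliser splits over a tame extension, over which the Killing form is unimodular on a Chevalley lattice. Gross's measure comes from the Galois invariants in that lattice, and they have index at most $q_E^{\dim\G}$ in their dual. The two normalisations thus differ by a bounded power of~$q_E$.

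The factor $q_E^{\,b}$ is too large for our purpose. We remove it by exploiting the fact that $b$ does not depend on the ramification of~$E$.

\begin{lemma}\label{neron}
For every $N$, the densities $d_v(C)$ with $v(\Delta)\le N$ are bounded independently of $v$ and~$C$.
\end{lemma}

\begin{proof}
By Theorem~\ref{crude}(i), we may discard finitely many places. Let $\varpi$ be a uniformiser of $\Oc=\Oc_v$, let $q=q_{F_v}$ and $n=\dim C$. We run N\'eron's smoothening process (chapter~3 of~\cite{BLR}) and keep track of its complexity.

A \emph{chart} consists of a smooth affine $\Oc$-scheme $Z$, a morphism $Z\to\G$ and finitely many functions $f_i$ on~$Z$. We require that their zero scheme in the generic fibre be mapped isomorphically onto an open subset of~$C$. The \emph{defect} of a common zero $x\in Z(\Oc)$ is the least valuation of a minor of order $\dim Z-n$ of the matrix $(df_i(x))$, where $\dim Z$ is the relative dimension.

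For the first chart, take $Z=\G$. As functions, take the matrix entries of $P(x)$, where $P$ is the minimal polynomial of~$\gamma$, and the differences $I(x)-I(\gamma)$, where $I$ runs over fixed generators of the ring of class functions. If $Y$ commutes with~$x$, the derivative of $P$ in the direction $xY$ is $P'(x)xY$. Such $Y$ form a direct summand of rank $\dim\G-n$ of the integral Lie algebra, and $P'(x)$ divides $\Delta$ in~$\Oc[x]$. So we do have a chart, and all defects are at most $N\dim\G$.

Given a chart, partition the zero set in the special fibre into smooth irreducible locally closed pieces $T$ on which $(df_i)$ has constant rank. After refining the partition, we may pass to a principal open subscheme of $Z$ in which $T$ is closed, and cut it down by a maximal set of the $f_i$ whose differentials are independent along~$T$. This does not change the defects. We may also assume that $T$ is defined in the special fibre by a part $z_1,\dots,z_e$ of a system of \'etale coordinates.

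If now $\dim Z=n$, the $f_i$ vanish on every component of $Z$ that contains an integral zero, and we stop. Suppose that $\dim Z>n$. Since $f_i$ and $df_i$ vanish on~$T$, we can write
\[
f_i=\varpi g_i+\sum_{a,a'}g_{iaa'}z_az_{a'}.
\]
An integral zero that reduces into $T$ satisfies $g_i\equiv0\bmod\varpi$. If some $g_i$ does not vanish identically on~$T$, we replace $T$ by the zero set of $g_i$ in~$T$, which has smaller dimension, and partition again. Otherwise we adjoin the functions~$z_a/\varpi$. The resulting scheme is smooth, the functions $f_i/\varpi^2$ are regular on it, and all the zeros in question lift to this new chart. Every partial derivative has been divided by $\varpi$ or~$\varpi^2$, so the defects have dropped.

The process ends after a number of rounds bounded in terms of $N$ and~$\G$. Each round involves only decompositions of varieties and ideal membership over the perfect residue field, followed by lifting of coefficients. The number and the degrees of the polynomials produced by these operations are bounded in terms of the input, independently of the field~\cite{DS}. Hence $C(F_v)\cap K_v$ is covered by $O_N(q^n)$ residue discs of smooth $\Oc$-schemes over $\G$ whose generic fibres are open in~$C$.

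On such a disc, $\Omega$ is $\varpi^l$ times a generator for some integer~$l$, so the disc has measure $q^{-n-l/2}$. Over a totally ramified extension $E$ of degree~$u$, the same disc embeds in $C(E)\cap\G(\Oc_E)$ and has measure $q^{-n-ul/2}$. By Theorem~\ref{crude}(ii), this is at most $q^b$ for every~$u$. Therefore $l\ge0$, and $d_v(C)=O_N(1)$.
\end{proof}

We apply the lemma when $v(\Delta)\le b/\eps$ and Theorem~\ref{crude} otherwise. This gives, for all finite places,
\begin{equation}\label{local}
d_v(C)\ll_\eps|\Delta|_v^{-\eps}.
\end{equation}

\subsection{The global estimate}

\begin{proof}[Proof of Theorem~\ref{coeff}]
Choose a continuous compactly supported $f\ge0$ on $G$ such that $J(\cdot,f)=1$ on each of the finitely many orbits in $C(F\otimes\R)$. Since $\Gamma$ has finite index in $\G(F)\cap K_{\rm f}$,
\[
a(C)=\int_{\Gamma\bs G}\sum_{\gamma\in\Gamma\cap C}f(x^{-1}\gamma x)\,dx
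\ll\int_{\G(F)\bs\G(\A)}\sum_{\gamma\in C(F)}(f\otimes1_{K_{\rm f}})(x^{-1}\gamma x)\,dx.
\]
Let $\varsigma$ be the Galois representation on the character group of~$\G_\gamma$. It depends only on~$C$, has no non-zero invariants, and has an image of bounded order. We unfold the last integral using Tamagawa measures, whose convergence factors are the $L_v(1,\varsigma)$. An adelic class contains at most $|\ker^1(F,\G_\gamma)|$ rational classes. The product of this number with the Tamagawa number of $\G_\gamma$ is $|\operatorname{Pic}\G_\gamma|$ (see \cite{San},~\cite{Ko2}), which is bounded. By the product formula, we obtain
\[
a(C)\ll L(1,\varsigma)\prod_{v<\infty}L_v(1,\varsigma)^{-1}d_v(C).
\]

Suppose that $v\notin S$ does not divide~$\Delta$. By section~7 of~\cite{Ko1}, the group $\G_\gamma$ is reductive over~$\Oc_v$, and $C(F_v)\cap K_v$ is a single $K_v$-orbit. So $\varsigma$ is unramified at~$v$, and
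\[
d_v(C)=q^{-\dim C}\,\frac{|\G(\mathbb F_q)|}{|\G_\gamma(\mathbb F_q)|}=L_v(1,\varsigma)\bigl(1+O(q^{-2})\bigr).
\]
By \eqref{local} and the divisor bound, the remaining places contribute $O((N\Delta)^{2\eps})$.

Finally, by Artin's induction theorem, a bounded power of $L(\cdot,\varsigma)$ is a product of bounded integral powers of Dedekind zeta functions. The fields involved have bounded degree and discriminant $O((N\Delta)^{O(1)})$. The Brauer--Siegel theorem gives $L(1,\varsigma)\ll(N\Delta)^\eps$.
\end{proof}

\section{Singular conjugacy classes}\label{sing}

\subsection{Root subsystems}

Let $\Sigma$ be the absolute root system of~$\G$. It is irreducible; let $r$ be its rank and $h$ its Coxeter number. A Levi subsystem is the intersection of $\Sigma$ with a linear subspace. For such a subsystem~$\Psi$, put
\[
\theta_\Psi=\max_{\Psi'}\frac{|\Psi\setminus\Psi'|}{|\Sigma\setminus\Psi'|},
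\]
where $\Psi'$ runs over the proper Levi subsystems. Then, for all~$\mu$,
\begin{equation}\label{layer}
\prod_{\alpha\in\Psi^+}(1+|\alpha(\mu)|)\ll\prod_{\alpha\in\Sigma^+}(1+|\alpha(\mu)|)^{\theta_\Psi}.
\end{equation}
Indeed, let $\Psi_u$ be the Levi subsystem spanned by the roots with $1+|\alpha(\mu)|\le e^u$. The logarithm of the left-hand side is $\frac12\int_0^\infty|\Psi\setminus\Psi_u|\,du+O(1)$, and the same holds with $\Sigma$ in place of~$\Psi$.

We call an irreducible Levi subsystem of rank two a \emph{plane}. Suppose that $\Psi$ has rank $j$ with $0<j<r$. Let $h_\Psi$ be the largest Coxeter number of a component of~$\Psi$. Let $n_\Psi$ be the largest number of planes that meet $\Psi$ and pass through a given root outside~$\Psi$.

\begin{lemma}\label{theta}
We have $\theta_\Psi\le n_\Psi/(n_\Psi+h-h_\Psi)$.
\end{lemma}

\begin{proof}
By Schur's lemma, the squared cosines of the angles between a root $\alpha$ and all positive roots add up to $|\Sigma^+|/r=h/2$. Applying this to each plane as well, we get
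\[
\sum_{\text{planes }\Xi\ni\alpha}(|\Xi^+|-2)=h-2.
\]
The same identity holds in each component of~$\Psi$. Let $\alpha\in\Psi\setminus\Psi'$. A plane $\Xi\ni\alpha$ that is not contained in $\Psi$ has at least $|\Xi^+|-2$ positive roots outside $\Psi\cup\Psi'$. Hence $\alpha$ shares a plane with at least $h-h_\Psi$ such roots. Each of those shares a plane with at most $n_\Psi$ positive roots of~$\Psi$. Thus
\[
(h-h_\Psi)\,|\Psi\setminus\Psi'|\le n_\Psi\,|\Sigma\setminus(\Psi\cup\Psi')|.\qedhere
\]
\end{proof}

The planes counted by $n_\Psi$ lie in an irreducible Levi subsystem of rank at most $j+1$. In a simply laced system, the number of planes through a root is the Coxeter number minus two. It is at most $2i-3$ in $B_i$ and~$C_i$, and it is $7$ in $F_4$ and $1$ in~$G_2$. For the classical types we obtain
\begin{equation}\label{classical}
\theta_\Psi\le
\begin{cases}
j/r&\text{in type }A_r,\\
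(2j-1)/(2r-1)&\text{in types }B_r,\ C_r,\\
(j-1)/(r-1)&\text{in type $D_r$, if }\Psi\not\cong A_1,A_2,\\
j/(2r-3)&\text{in type $D_r$, if }\Psi\cong A_1\text{ or }A_2.
\end{cases}
\end{equation}

The bounds for the other types are listed in the middle column of the following table. For $E_r$, we use that the largest simply laced Coxeter numbers in ranks $1,\dots,8$ are $2$, $3$, $4$, $6$, $8$, $12$, $18$,~$30$. The first entry for $E_6$ comes directly from the definition, since a proper Levi subsystem omits at least $16$ positive roots. For $D_4$, we exclude $\Psi\cong A_3$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|l|l}
\Sigma&\text{bound for }\theta_\Psi,\ j=1,2,\dots&b_1,b_2,\dots\\ \hline
G_2&\frac15&\frac13\\
D_4&\frac15,\frac25,\frac12&\frac15,\frac25,\frac35\\
F_4&\frac1{11},\frac3{11},\frac7{13}&\frac18,\frac13,\frac35\\
E_6&\frac1{16},\frac2{11},\frac13,\frac12,\frac57&\frac1{12},\frac2{11},\frac13,\frac{23}{45},\frac57\\
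E_7&\frac1{17},\frac2{17},\frac29,\frac13,\frac12,\frac8{11}&\frac1{17},\frac17,\frac{13}{49},\frac{13}{33},\frac{14}{25},\frac34\\
E_8&\frac1{29},\frac2{29},\frac2{15},\frac15,\frac5{16},\frac8{17},\frac7{10}&\frac1{23},\frac2{17},\frac7{34},\frac7{22},\frac{41}{91},\frac35,\frac79
\end{array}
\]

The last column has the following meaning. Let $\varpi_1,\dots,\varpi_r$ be the fundamental weights and $\rho_\Sigma$ their sum. For every dominant coweight~$\lambda$, the $j$ smallest of the numbers $\varpi_i(\lambda)$ add up to at least $b_j\rho_\Sigma(\lambda)$. By concavity, it suffices to check this on the fundamental coweights, so $b_j$ is read off from the inverse Cartan matrix. In the row for~$D_4$, we admit only coweights invariant under triality, for which the extreme vectors $(\varpi_i(\lambda))_i$ are $(1,2,1,1)$ and $(2,3,2,2)$. In every case the table shows that
\begin{equation}\label{table}
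\theta_\Psi\le b_j.
\end{equation}

\subsection{The number of classes}

\begin{theorem}\label{count}
Let $\lambda\in\af^+$, and let $\Psi$ be a Levi subsystem of~$\Sigma$. The elements $\gamma\in\Gamma$ with $H(\gamma)=\lambda+O(1)$ whose centraliser has root system $\Psi$ lie in
\[
O\bigl(e^{(1-\theta_\Psi)\la\rho,\lambda\ra}\bigr)
\]
geometric conjugacy classes.
\end{theorem}

\begin{proof}
Let $j$ be the rank of $\Psi$ and $k=r-j$. If $k=0$, then $\gamma$ is central, so we assume $k>0$. For each embedding $\sigma:F\to\C$, the corresponding component of $\lambda$ is conjugate to a dominant coweight $\lambda_\sigma$ of~$\Sigma$, and $\la\rho,\lambda\ra=\sum_\sigma\rho_\Sigma(\lambda_\sigma)$. We shall use the fact that a fixed number field has $O(1+\prod_\sigma R_\sigma)$ integers $x$ with $|\sigma x|\le R_\sigma$ for all embeddings~$\sigma$.

\emph{Regular classes, exceptional groups and triality forms.}
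A semisimple class is determined by the values of the $r$ fundamental characters. A Galois orbit of fundamental weights defines an extension $F'$ of~$F$, and the corresponding values at $\gamma$ are the conjugates of one integer of~$F'$. Over~$\sigma$, they are $O(e^{\varpi_i(\lambda_\sigma)})$.

Let $\bar\lambda$ be the average of $\sum_\sigma\lambda_\sigma$ under the Galois action on the Dynkin diagram. We multiply by a unit of~$F'$, depending only on~$\lambda$, that makes the bounds at all embeddings comparable, and we expand in an $F$-basis of~$F'$. The class is now determined by $r$ coordinates in~$F$, the $i$th of which takes $O(e^{\varpi_i(\bar\lambda)})$ values.

The classes in question lie on a subvariety of dimension $k$ and bounded degree, namely the image of the common kernel of the roots in~$\Psi$. Slicing each component by a non-constant coordinate and using induction on the dimension, we see that their number is at most a constant times the product of the $k$ largest numbers $e^{\varpi_i(\bar\lambda)}$. For $j=0$ this is $e^{\la\rho,\lambda\ra}$, as required. For exceptional groups and triality forms it is at most $e^{(1-b_j)\la\rho,\lambda\ra}$, and we apply~\eqref{table}. In a triality form, the case $\Psi\cong A_3$ does not arise. Indeed, the Weyl orbit of $\Psi$ is Galois stable, whereas triality permutes the three orbits of that type.

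In the remaining cases, $0<j<r$. We attach to $\gamma$ a polynomial $g$ that determines its class up to boundedly many choices. After splitting into boundedly many cases, we may assume that the degree of $g$ is fixed and that, under each embedding, the logarithms of the moduli of its roots are fixed up to~$O(1)$ (in types $B$, $C$, $D$, their positive parts). We may also assume that $\lambda=H(\gamma)$ for one of the elements being counted.

\emph{Type $A_r$.}
The characteristic polynomial of $\gamma$ in the standard representation has coefficients in~$\Oc_E$. Here $E=F$ for inner forms, and $E$ is a quadratic extension for outer forms. Let $g$ be its square-free part, which has degree $k+1$. Let $\lambda'_\sigma$ be obtained from $\lambda_\sigma$ by keeping one entry for each distinct eigenvalue.

Denote the elementary symmetric functions of the roots of $g$ by~$e_i$. The last one is a unit and takes $O(1)$ values. For $i\le k$, the bounds for $e_i$ at the embeddings $\sigma$ of $E$ have product $O(\exp\sum_\sigma\varpi_i(\lambda'_\sigma))$, where $\varpi_i$ now refers to~$A_k$. For inner forms, the number of polynomials $g$ is therefore
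\begin{equation}\label{typeA}
O\Bigl(\exp\sum_{\sigma:F\to\C}\rho_{A_k}(\lambda'_\sigma)\Bigr).
\end{equation}
For outer forms there are twice as many embeddings, but $e_{k+1-i}=e_{k+1}\bar e_i$. So only half of the coefficients are free, and a middle one is confined to an $F$-line. Since $(x,x')\mapsto x+\vartheta x'$ is injective on that line for $\vartheta\in\Oc_E\setminus F$, the bound for the middle coefficient may be replaced by its square root. We again obtain~\eqref{typeA}.

In view of~\eqref{classical}, it remains to show that $\rho_{A_k}(\lambda'_\sigma)\le\frac kr\rho_{A_r}(\lambda_\sigma)$. For a fixed ordered pattern of multiplicities, both sides are linear. So we may assume that $\lambda'_\sigma$ has $a\ge1$ entries $1$ and $a'\ge1$ entries~$0$, and that $\lambda_\sigma$ has $\tilde a\ge a$ entries $1$ and $\tilde a'\ge a'$ entries~$0$. The claim becomes
\[
\frac{aa'}{a+a'-1}\le\frac{\tilde a\tilde a'}{\tilde a+\tilde a'-1},
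\]
which holds because the left-hand side is non-decreasing in each variable.

\emph{Types $B_r$, $C_r$, $D_r$ without triality.}
Let $z_1^{\pm1},\dots,z_r^{\pm1}$ be the eigenvalues of $\gamma$ in the standard representation, apart from an eigenvalue $1$ in type~$B_r$. Put $y_i=z_i+z_i^{-1}$. Let $g\in\Oc_F[y]$ be the monic polynomial whose roots are the distinct $y_i\ne\pm2$. Its degree $k'$ is at most~$k$. If $x_1\ge\dots\ge x_{k'}$ are the corresponding numbers $\bigl|\log|\sigma z_i|\bigr|$, the $i$th coefficient of $\sigma g$ is $O(e^{x_1+\dots+x_i})$. The embedding $\sigma$ thus contributes $\rho_{C_{k'}}(x)$ to the logarithm of the number of polynomials.

By linearity, we may again assume that $\lambda_\sigma$ has $\tilde a\ge1$ entries~$1$, that $x$ has $a\le\tilde a$ entries~$1$, and that all other entries vanish. Then $2\rho_\Sigma(\lambda_\sigma)=\tilde a(2r+\iota-\tilde a)$, where $\iota=0,1,-1$ in types $B$, $C$,~$D$. This is non-decreasing in $\tilde a\le r$, so for $a\ge1$
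\[
\frac{\rho_{C_{k'}}(x)}{\rho_\Sigma(\lambda_\sigma)}\le\frac{2k+1-a}{2r+\iota-a}\le\frac{2k}{2r+\iota-1}.
\]
For $a=0$ the ratio vanishes. By~\eqref{classical}, it is at most $1-\theta_\Psi$ unless $\Sigma=D_r$ and $\Psi\cong A_j$ with $j\le2$.

In that last case exactly one value $y_0$ is repeated, namely $j+1$ times, so $y_0\in\Oc_F$. We count $y_0$ and the polynomial of degree $k-1$ formed from all the other $y_i$ separately. If the entry of $\lambda_\sigma$ belonging to $y_0$ is~$0$, the preceding computation bounds the ratio by $(k-1)/(r-1)=1-j/(r-1)$. If that entry is~$1$, put $u=2r-1-\tilde a\ge2$. The ratio is then at most
\[
\frac{(\tilde a-j-1)u+2}{\tilde au}\le1-\frac j{\tilde a}\le1-\frac jr.
\]
Both bounds are at most $1-j/(2r-3)\le1-\theta_\Psi$.
\end{proof}

\section{Test functions}\label{test}

Throughout this section, we fix $\nu^*,\lambda^*\in\af^+$ with the same centraliser $L$ and with $w_0\lambda^*=-\lambda^*$. The case $\nu^*=\lambda^*=0$ is allowed. Implied constants may depend on these data.

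\subsection{Orbital measures of balls}

Let $\tf$ be a Cartan subalgebra of $\lf$ and $\xi\in\tf$. We denote by $B(\xi,R)$ the ball of radius $R$ about $\xi$ in~$\lf$.

\begin{lemma}\label{balls}
\begin{enumerate}
\item[(i)] For regular $\eta\in\lf$ and $R\ge1$, we have
\[
\omega_\eta(B(\xi,R))\ll R^{O(1)}/\beta^L(\xi).
\]
The left-hand side vanishes unless $\dist(\eta,\xi)\ll R$.
\item[(ii)] There is a constant $R_0$ such that $\omega_{\eta,\cf}(B(\xi,R_0))\gg1/\beta^L(\xi)$ whenever $(\tf,\cf,\eta)$ is the parameter of an irreducible tempered representation of $L$ and $|\eta-\xi|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_1$ be a large constant. Start with $\zeta=\xi$ and $R'=R$. As long as a root of $\lf$ satisfies $0<|\alpha(\zeta)|<A_1R'$, project $\zeta$ to the common kernel of $\alpha$ and of the roots that already vanish on~$\zeta$, and multiply $R'$ by a suitable constant. We end up with $R\le R'\ll R$ and $|\zeta-\xi|\le R'$, where every root satisfies $\alpha(\zeta)=0$ or $|\alpha(\zeta)|\ge A_1R'$.

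Let $M$ be the centraliser of $\zeta$ in $L$, and write $\lf=\mf^\perp\oplus\mf$. For $Z\in\mf^\perp$, define $Y\in\mf^\perp$ by $[Y,\zeta]=Z$, so that $|Y|\ll|Z|/(A_1R')$. On the set of $(Z,U)\in\mf^\perp\times\mf$ with $|Z|,|U|<4R'$, consider the map
\[
\Theta(Z,U)=\Ad(\exp Y)(\zeta+U)=\zeta+Z+U+\sum_{n\ge1}(\ad Y)^n\Bigl(\frac U{n!}+\frac Z{(n+1)!}\Bigr).
\]
Its derivative differs from the identity by $O(1/A_1)$. For large~$A_1$, it is thus a diffeomorphism onto a set that contains $B(\xi,R)$ and has diameter~$O(R')$.

Since $U$ commutes with~$\zeta$, we have $|D^{L/M}(\zeta+U)|\asymp|D^{L/M}(\zeta)|$, and $\dist(\zeta+U,\xi)\ll R$ if $U$ is semisimple. The invariant measure on $L/M$ is comparable to $dY=|D^{L/M}(\zeta)|^{-1}dZ$. Therefore
\begin{equation}\label{pull}
\Theta^*\omega_\eta\asymp|D^{L/M}(\zeta)|^{-1/2}\,dZ\otimes\sum_{\eta'}\omega^M_{\eta'-\zeta},
\end{equation}
where $\eta'$ runs over the boundedly many $M$-orbits in $\mf$ that are $L$-conjugate to~$\eta$. Moreover,
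\[
|D^{L/M}(\zeta)|^{1/2}\ll\beta^L(\xi)\ll R^{O(1)}|D^{L/M}(\zeta)|^{1/2}.
\]
Assertion (i) now follows from Theorem~\ref{orb}(i).

For (ii), take $R=1$ and pass to the limit within $\cf$ in~\eqref{pull}. We have to bound from below the mass that $\omega^M_{\eta-\zeta,\cf}$ gives to the open ball $|U|<3R'$. Here $\cf$ also denotes the chamber for $M$ that it determines. Let $\Sigma_0$ be the set of imaginary roots of $\lf$ that vanish on~$\eta$. They are all roots of~$\mf$. By integrality, the other imaginary roots are bounded away from zero on~$\eta$.

Thus $\eta-\zeta$ lies in the compact set of those $X$ in the chamber for which $|X|\le2R'$, the roots in $\Sigma_0$ vanish on~$X$, and the other imaginary roots of $\mf$ obey the same lower bound. Only finitely many such sets occur. Since $\omega_{\eta,\cf}\ne0$, Theorem~\ref{orb}(ii), applied to $L$ and to~$M$, shows that $\omega^M_{X,\cf}$ gives positive mass to the ball for every $X$ in the set. That mass is lower semicontinuous in~$X$, so it has a positive minimum.
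\end{proof}

Fix an everywhere positive Schwartz function $\varphi_0$ on $\lf$ with $\hat\varphi_0\in C_c^\infty(\Uc)$. For example, take $|\psi|^2*|\psi|^2$, where $\hat\psi\ne0$ has small support. Put
\[
\varphi(Y)=\beta^L(\xi)\,\varphi_0(Y-\xi).
\]
By Lemma~\ref{balls}(i), $\omega_\eta(\varphi)$ decays faster than any power of $1+\dist(\eta,\xi)$, uniformly in~$\xi$. Weyl's integration formula then gives
\begin{equation}\label{mass}
\int_\lf\varphi(Y)\bigl(1+\dist(Y,\xi)\bigr)^N|D^L(Y)|^{-1/2}\,dY\ll_N1.
\end{equation}
By Theorem~\ref{orb}(iv) and Lemma~\ref{balls}(ii), every irreducible tempered representation $\tau$ of $L$ satisfies
\begin{equation}\label{positive}
\begin{aligned}
&\tr\tau(\varphi_L)\ge0,\\
&\tr\tau(\varphi_L)\gg1\quad\text{if $\tau$ has parameter $(\tf,\cf,\eta)$ with }|\eta-\xi|\le1.
\end{aligned}
\end{equation}

\subsection{The geometric side}

Let $\lambda=t\lambda^*$, where $t$ is large. For $X\in\Uc$, the element $\lambda$ can be recovered from the generalised eigenspaces of $\gamma=\exp(\lambda+X)$ on~$\g$. Hence $G_\gamma=L_X$, and $(x,X)\mapsto x^{-1}\gamma x$ induces an open embedding of $L\bs(G\times\Uc)$ in~$G$. Fix $f_0\in C_c^\infty(G)$ with integral~$1$. We define $f=f_{t,\xi}\in C_c^\infty(G)$ to be zero outside the image of this embedding, and on the image we set
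\[
f(x^{-1}\gamma x)=\frac{e^{-\la\nu^*,X\ra}}{|D^{G/L}(\gamma)|^{1/2}j(X)^{1/2}}\int_L\hat\varphi(\Ad(l)X)f_0(lx)\,dl.
\]

\begin{lemma}\label{geomside}
For every $\eps>0$, we have $J(f)\ll_\eps e^{\eps t}\bigl(\beta(\xi)+e^{\la\rho,\lambda\ra}\bigr)$.
\end{lemma}

\begin{proof}
An element of $\Gamma$ contributes only if it is conjugate to some $\gamma=\exp(\lambda+X)$ with semisimple $X\in\Uc$. Then $H(\gamma)=\lambda+O(1)$. The roots that are trivial on $\gamma$ are those vanishing on $\lambda$ and on~$X$, so the root system $\Psi$ of the centraliser in $\G$ is a Levi subsystem. The root system of $\lf_{X,\C}$ consists of one copy of $\Psi$ for each embedding of~$F$. By \eqref{layer}, we get $\beta_X(Y)\ll\beta(Y)^{\theta_\Psi}$.

The definition of $f$ shows that $|J(\gamma,f)|\asymp|\omega_X(\hat\varphi)|$. Hence $J(\gamma,f)\ll\beta(\xi)^{\theta_\Psi}$ by Theorem~\ref{orb}(iii), \eqref{temperate} and~\eqref{mass}. Theorems \ref{coeff} and~\ref{count} now give
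\[
J(f)\ll e^{\eps t}\sum_\Psi\beta(\xi)^{\theta_\Psi}e^{(1-\theta_\Psi)\la\rho,\lambda\ra},
\]
and $0\le\theta_\Psi\le1$.
\end{proof}

\subsection{The spectral side}

If $L_\pi\subset L$, we denote by $\tau_\pi^L$ the tempered representation of $L$ induced from~$\tau_\pi$.

\begin{lemma}\label{specside}
Let $\pi$ be irreducible and unitary.
\begin{enumerate}
\item[(i)] For every $N$, we have $\tr\pi(f)\ll_Ne^{\la\nu_\pi,\lambda\ra}\bigl(1+\dist(\chi_\pi,i\xi)\bigr)^{-N}$.
\item[(ii)] There are $\delta_0,c>0$ such that, if $|\nu_\pi-\nu^*|\le\delta\le\delta_0$, then $L_\pi\subset L$ and
\[
e^{-\la\nu_\pi,\lambda\ra}\tr\pi(f)=\tr\tau^L_\pi(\varphi_L)+O(\delta+e^{-ct}).
\]
\end{enumerate}
The implied constants do not depend on $\pi$, $\xi$, $t$ or~$\delta$.
\end{lemma}

\begin{proof}
We have $\tr\pi(f)=\int T_\pi\hat\varphi$, where $T_\pi$ is the invariant function on $\Uc$ given by
\[
|D^L(X)|^{1/2}T_\pi(X)=e^{-\la\nu^*,X\ra}\Phi_\pi(\exp(\lambda+X)).
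\]
For any invariant function $T$ on $\Uc$ and $\hat\psi\in C_c^\infty(\Uc)$, Weyl's integration formula and Theorem~\ref{orb}(iii) give
\begin{equation}\label{sup}
\int T\hat\psi\ll\sup_\Uc\bigl(|D^L|^{1/2}|T|\bigr)\int_\lf|\psi|\,|D^L|^{-1/2}.
\end{equation}
For $T=T_\pi$, the supremum is $O(e^{\la\nu_\pi,\lambda\ra})$ by Lemma~\ref{exponents}(i). In view of~\eqref{mass}, this proves (i) when $d=\dist(\chi_\pi,i\xi)$ is at most~$1$.

If $d>1$, choose representatives $\chi,\mu\in\hf$ of $\chi_\pi$ and $i\xi$ at distance~$d$. Choose a linear form $\ell$ of norm one such that $|\ell(w\chi-\mu)|\gg|w\chi-\mu|$ for all $w\in W$. The polynomial
\[
z(\eta)=\prod_{w\in W}\frac{\ell(w\eta-\mu)}{\ell(w\chi-\mu)}
\]
is $W$-invariant and satisfies $z(\chi)=1$. We have $|w\chi-\mu|\ge d$ and hence $|w\eta-\mu|\le|\eta-\mu|+2|w\chi-\mu|$. Treating the factor with $w=1$ separately, we get
\[
z(\eta)\ll d^{-1}\bigl(1+\dist(\eta,\mu)\bigr)^{|W|}.
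\]
Extend $z$ to an invariant polynomial on~$\g_\C$. Harish-Chandra's descent of invariant eigendistributions (Part~II of~\cite{Va}) shows that $\int T_\pi\hat\varphi$ does not change if $\varphi(Y)$ is multiplied by $z(iY+\nu^*)^N$. Now (i) follows from \eqref{sup} and~\eqref{mass}.

For small $\delta_0$, every simple root that is positive on $\nu^*$ is positive on~$\nu_\pi$, so $L_\pi\subset L$. By \eqref{sup} and~\eqref{mass}, assertion (ii) will follow if we show that, for regular $\gamma=\exp(\lambda+X)$ with $X\in\Uc$,
\begin{equation}\label{leading}
e^{-\la\nu_\pi,\lambda\ra-\la\nu^*,X\ra}\Phi_\pi(\gamma)=\Phi_{\tau^L_\pi}(\exp X)+O(\delta+e^{-ct}).
\end{equation}

We first discard the modules $S_{\pi'}$ in Theorem~\ref{char}(i). Take $\delta_0<c_0/3$. If $\nu^*=0$, there are none, by Lemma~\ref{exponents}(ii). Otherwise $\lambda^*-c_1\nu^*\in\af^+$ for some $c_1>0$, and the same lemma gives
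\[
\la\nu_\pi-\nu_{\pi'},\lambda^*\ra\ge c_1\la\nu_\pi-\nu_{\pi'},\nu^*\ra\ge c_1|\nu^*|(c_0-2\delta_0).
\]
By Lemma~\ref{exponents}(i), these modules contribute $O(e^{-ct})$ to~\eqref{leading}.

Next, $S_\pi$ is induced from the representation $S^L=\Ind^L_{P_\pi\cap L}(\tau_\pi\otimes e^{\nu_\pi})$ of~$L$. Consider a term $\gamma'=x\gamma x^{-1}\in L$ of~\eqref{ind} other than the class of $\gamma$ itself. The element $\Ad(x)\lambda$ lies in $\lf$ and is $L$-conjugate to $w\lambda$ for some $w\in W_0$. We have $w\lambda\ne\lambda$, because otherwise $x\in L$. Hence
\[
\Phi_{S^L}(\gamma')\ll\max_{w\lambda\ne\lambda}e^{\la\nu_\pi,w\lambda\ra}.
\]
Since $\nu^*$ and $\lambda^*$ lie in the same open face of~$\af^+$, we have $\la\nu^*,w\lambda^*\ra<\la\nu^*,\lambda^*\ra$ for these~$w$. For small~$\delta_0$, such terms again contribute $O(e^{-ct})$.

By Lemma~\ref{exponents}(iii), the remaining term is
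\[
\Phi_{S^L}(\gamma)=e^{\la\nu_\pi,\lambda\ra}\Phi_{S^L}(\exp X).
\]
Unitarity is essential here, as it rules out an oscillating factor. Finally, we apply \eqref{ind} within~$L$. On the $L$-conjugates of $\exp X$ in~$L_\pi$, the character $e^{\nu_\pi}$ equals $e^{\la\nu^*,X\ra}(1+O(\delta))$. Together with Theorem~\ref{char}(ii), this proves~\eqref{leading}.
\end{proof}

\section{Proof of the density theorem}\label{proof}

\subsection{The extremal exponent}

Fix $\eps>0$. With $A$ as in Lemma~\ref{exponents}(iv) and $t\ge0$, put
\[
Q(\nu)=s(\nu)+\eps|\nu|^2,\qquad v_t(\mu)=\bigl(1+e^{-t}\beta(\mu)\bigr)^{-A}
\]
and
\[
M(t)=\sup_\mu\;v_t(\mu)\sum_{\pi\in\Pi(\mu)}m(\pi)e^{tQ(\nu_\pi)}.
\]
By that lemma, $M(t)\ll e^{O(t)}$. The trivial representation shows that $M(t)\gg1$. So $\kappa=\limsup_{t\to\infty}t^{-1}\log M(t)$ is finite. We shall prove that
\begin{equation}\label{goal}
\kappa\le1+O(\eps),
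\end{equation}
where the implied constant depends only on~$G$. Taking $t=\log\beta(\mu)$, we then get
\begin{equation}\label{final}
\sum_{\pi\in\Pi(\mu)}m(\pi)\beta(\mu)^{s(\nu_\pi)}\ll_\eps\beta(\mu)^{1+O(\eps)}.
\end{equation}
This implies Theorem~\ref{main} by Theorem~\ref{char}(iii).

The exponents $\nu_\pi$ lie in a bounded set, which is covered by $t^{O(1)}$ balls of radius~$1/t$. We can therefore find a sequence of values $t\to\infty$ and a point $\nu^*\in\af^+$ such that the terms with $\nu_\pi=\nu^*+o(1)$ alone give $M(t)\ge e^{(\kappa-o(1))t}$. From now on, $t$ runs through this sequence. By Lemma~\ref{exponents}(iii), $w_0\nu^*=-\nu^*$.

\begin{lemma}\label{support}
There is $H\in\af^+$ that is fixed by the centraliser $L$ of $\nu^*$ and satisfies
\[
w_0H=-H,\qquad\la\rho,H\ra\le1,\qquad\la\nu^*,H\ra=s(\nu^*).
\]
\end{lemma}

\begin{proof}
If $\nu^*=0$, take $H=0$. Otherwise $s=s(\nu^*)$ is positive. By the definition of~$s$, we have $s\rho-\nu^*=\sum c_\alpha\alpha$, summed over the simple roots, with all $c_\alpha\ge0$ and with $c_{\alpha_0}=0$ for some~$\alpha_0$. Distinct simple roots have non-positive inner product, so $\la\nu^*,\alpha_0\ra\ge s\la\rho,\alpha_0\ra>0$. The fundamental coweight belonging to $\alpha_0$ is therefore fixed by~$L$. Let $H_0$ be its multiple with $\la\rho,H_0\ra=1$. Then $\la\nu^*,H_0\ra=s$, and $H=\frac12(H_0-w_0H_0)$ has the required properties.
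\end{proof}

Put $\lambda^*=H+2\eps\nu^*$ and $\lambda=t\lambda^*$. The pair $\nu^*$, $\lambda^*$ satisfies the assumptions of section~\ref{test}, and $\la\rho,\lambda^*\ra\le1+O(\eps)$. For $\nu\in\af^+$, we have
\begin{equation}\label{tangent}
\la\nu,\lambda^*\ra\le Q(\nu)+\eps|\nu^*|^2-\eps|\nu-\nu^*|^2,
\end{equation}
with equality at $\nu=\nu^*$. Consider the linearised quantity
\[
M'(t)=\sup_\mu\;v_t(\mu)\sum_{\pi\in\Pi(\mu)}m(\pi)e^{\la\nu_\pi,\lambda\ra}.
\]
By \eqref{tangent} and the choice of our sequence,
\begin{equation}\label{Mprime}
M'(t)=e^{(\kappa+\eps|\nu^*|^2+o(1))t}.
\end{equation}
Fix $\delta>0$. If the sum is restricted to $|\nu_\pi-\nu^*|>\delta$, then \eqref{tangent} shows that the supremum is at most $e^{(-\eps\delta^2+o(1))t}M'(t)=o(M'(t))$.

\subsection{Positivity of the dominant terms}

For each~$t$, put $V=M'(t)/v_t(\mu)$, where $\mu$ is chosen so that
\[
\sum_{\pi\in\Pi(\mu)}m(\pi)e^{\la\nu_\pi,\lambda\ra}\ge V/2.
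\]
Let $\delta\le\delta_0$. The implied constants below do not depend on $\delta$ or~$t$, and $t$ is taken large in terms of~$\delta$.

The representations with $|\nu_\pi-\nu^*|\le\delta$ contribute at least $V/3$ to this sum. For each of them, choose an irreducible constituent of $\tau^L_\pi$ and its parameter $(\tf,\cf,\eta)$. Then $\dist(i\eta,\mu)=O(1)$, so the points $\eta$ lie in boundedly many unit balls of finitely many Cartan subalgebras. Hence there are $\tf$ and $\xi\in\tf$, with $\dist(i\xi,\mu)=O(1)$, such that the representations with $\eta\in\tf$ and $|\eta-\xi|\le1$ contribute $\gg V$. We call them the selected representations and apply the trace formula to $f=f_{t,\xi}$.

By the definition of $M'(t)$ and~\eqref{temperate}, the sum of $m(\pi)e^{\la\nu_\pi,\lambda\ra}$ over any $\Pi(\mu')$ is $\ll V(1+\dist(\mu',\mu))^{O(1)}$. Covering $\hf$ by unit balls, we get for a large fixed~$N$
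\begin{equation}\label{total}
\sum_\pi m(\pi)e^{\la\nu_\pi,\lambda\ra}\bigl(1+\dist(\chi_\pi,i\xi)\bigr)^{-N}\ll V.
\end{equation}
In the same way, the part of this sum with $|\nu_\pi-\nu^*|>\delta$ is~$o(V)$. By Lemma~\ref{specside}(i), those representations contribute $o(V)$ to~$J(f)$.

Now let $|\nu_\pi-\nu^*|\le\delta$, and put $x_\pi=e^{-\la\nu_\pi,\lambda\ra}\Re\tr\pi(f)$. Lemma~\ref{specside}(ii) and \eqref{positive} give $x_\pi\ge-O(\delta)$. Lemma~\ref{specside}(i) gives $x_\pi\ll(1+\dist(\chi_\pi,i\xi))^{-2N}$. Taking the geometric mean of the two bounds, we find
\[
x_\pi\ge-O(\delta^{1/2})\bigl(1+\dist(\chi_\pi,i\xi)\bigr)^{-N}.
\]
For the selected representations, the second part of \eqref{positive} gives $x_\pi\ge c_2-O(\delta)$ with a constant $c_2>0$. Summing with the help of~\eqref{total}, we obtain
\[
\Re J(f)\ge\bigl(c_3-O(\delta^{1/2})-o(1)\bigr)V
\]
with a constant $c_3>0$.

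We fix $\delta$ so small that this yields $V\ll|J(f)|$. We have $v_t\le1$ and $v_t(\mu)\beta(\xi)\ll e^t$. So Lemma~\ref{geomside} shows that
\[
M'(t)\ll v_t(\mu)\,|J(f)|\ll e^{\eps t}\bigl(e^t+e^{t\la\rho,\lambda^*\ra}\bigr)\ll e^{(1+O(\eps))t}.
\]
Comparison with \eqref{Mprime} proves~\eqref{goal}, and with it Theorem~\ref{main}.\qed

\section{Examples}

\subsection{Cohomology with large coefficients}

Let $V$ now denote an irreducible finite-dimensional representation of~$G$. Matsushima's formula (chapter~VII of~\cite{BW}) reads
\[
\dim H^i(\Gamma,V)=\sum_\pi m(\pi)\dim H^i(\g,K;\pi\otimes V).
\]
Every $\pi$ that contributes has the infinitesimal character of~$V^*$, so $\beta(\chi_\pi)\asymp\dim V$ by Weyl's dimension formula.

By Vogan and Zuckerman~\cite{VZ}, such a representation is cohomologically induced from a character of a reductive subgroup~$M$. Its cohomology has bounded dimension, and $\nu_\pi$ is conjugate to the half-sum of the positive restricted roots of~$M$. Thus $s(\nu_\pi)$ takes finitely many values. Let $s_i$ be the least value that occurs in degree~$i$ for some~$V$. From~\eqref{final} we get the following.

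\begin{cor}
We have $\dim H^i(\Gamma,V)\ll_{\Gamma,\eps}(\dim V)^{1-s_i+\eps}$ for all~$V$.
\end{cor}

Tempered representations contribute only in the degrees $i$ with
\[
|2i-\dim G/K|\le\operatorname{rank}G-\operatorname{rank}K.
\]
In every other degree, $s_i>0$, and the corollary saves a power over the trivial bound $O(\dim V)$. It saves nothing inside that range, where other methods are needed (see~\cite{Ma} for~$\operatorname{GL}_2$).

\subsection{Unitary groups of real rank one}

Let $G$ be the product of $\SU(n,1)$ and a compact group. A representation with cohomology in degree $i\le n$ comes from a subgroup $M$ whose non-compact part is $\SU(n-l,1)$ with $l\le i$. Then $s(\nu_\pi)=(n-l)/n$. Hence
\[
\dim H^i(\Gamma,V)\ll(\dim V)^{i/n+\eps},
\]
as stated in the introduction. This covers the lattices defined by hermitian forms as well as those defined by division algebras.

\subsection{Special linear groups}

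For $G=\SL_n(\C)$, the subgroups $M$ correspond to the partitions $n_1\ge n_2\ge\cdots$ of~$n$. The cohomology begins in degree $\sum_{a<a'}n_an_{a'}\ge n(n-n_1)/2$. Evaluating $\nu_\pi$ on the first fundamental coweight gives $s(\nu_\pi)\ge(n_1-1)/(n-1)$. Consequently,
\[
\dim H^i(\Gamma,V)\ll(\dim V)^{i/i_0+\eps}\qquad\text{for }i\le i_0=n(n-1)/2.
\]

For $G=\SL_n(\R)$, a Maass form on $\Gamma\bs G/K$ has a spectral parameter $(\chi_1,\dots,\chi_n)$. We normalise it so that the constant function has $\chi_1=(n-1)/2$. Let $\sigma\ge0$. By~\eqref{final}, the number of linearly independent forms with $\max_a|\Re\chi_a|\ge\sigma$ and with parameter in the unit ball about $\mu$ is
\[
\ll_{\Gamma,\eps}\prod_{a<a'}\bigl(1+|\mu_a-\mu_{a'}|\bigr)^{1-\frac{2\sigma}{n-1}+\eps}.
\]

\end{document}
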